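\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\binom{2n}{n}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Small prime factors of binomial coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n$, the primes $p\le n$ not dividing $\bn$ have
reciprocal sum at most $(\frac{12}{13}+o(1))\log\log\log n$. Hence the primes
that divide $\bn$ have reciprocal sum asymptotic to $\log\log n$, as predicted
by Erd\H os, Graham, Ruzsa and Straus. We also prove that for $2k\le n\le k^2$
the least prime factor of $\binom nk$ is at most $\max(n/k,(\log k)^{o(1)})$,
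which confirms in this range a conjecture of Erd\H os, Lacampagne and Selfridge.
Both results come from an equidistribution theorem for the leading digits of a
fixed integer $N$ in a varying base, which may be smaller than any power of
$\log N$.
\end{abstract}

\maketitle

\section{Introduction}

Every prime in $(n,2n]$ divides $\bn$, while for smaller primes the answer
depends on the digits of $n$. In 1975, Erd\H os, Graham, Ruzsa and Straus
\cite{EGRS} studied the primes that are missed, through the sum
\[
f(n)=\sum_{p\le n,\ p\,\nmid\,\bn}\frac1p .
\]
They showed that $f$ has mean value $\sum_{j\ge2}2^{-j}\log j$, and asked whether
it is bounded (see also \cite[Problem 377]{Bloom}). For all large $n$ they
obtained $f(n)\le c\log\log n$ with some $c<1$. They predicted that every $c>0$
is admissible, that is,
\begin{equation}\label{EGRSconj}
\sum_{p\le n,\ p\,\mid\,\bn}\frac1p\sim\log\log n\qquad(n\to\infty).
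\end{equation}

The prime factors of an individual binomial coefficient have since been studied
with exponential sums over primes by Sander \cite{San}, by Granville and Ramar\'e
\cite{GR}, and by Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen
\cite{MRSTT}. The equidistribution estimate of \cite{MRSTT}, which has the widest
range, applies to primes exceeding $\exp((\log n)^{2/3+\eps})$. The primes below
this limit already have reciprocal sum larger than $\frac23\log\log n$, and we
know of no earlier proof of \eqref{EGRSconj}.

We establish \eqref{EGRSconj} with a much smaller error term.

\begin{thm}\label{thm1}
Fix $\eps>0$ and put $y=\exp\big((\log\log n)^{12/13+\eps}\big)$. For all $n\ge3$,
\[
\sum_{y<p\le n,\ p\,\nmid\,\bn}\frac1p\ll_\eps1 .
\]
Consequently $f(n)\le(\frac{12}{13}+o(1))\log\log\log n$ as $n\to\infty$, and
\eqref{EGRSconj} holds.
\end{thm}

We do not decide whether $f$ is bounded. That would give a finite set of odd
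primes, at least one of which divides $\bn$ for each large $n$, and no such set
is known.

Our second problem concerns the least prime factor $p(n,k)$ of $\binom nk$, where
$n\ge2k$. Erd\H os, Lacampagne and Selfridge \cite{ELS1} conjectured that
$p(n,k)\le\max(n/k,k)$ with finitely many exceptions. They suggested that the
second entry $k$ can be lowered to $\sqrt k$, and perhaps that
\begin{equation}\label{ELSconj}
p(n,k)\le\max\big(n/k,\,O(\log k)\big);
\end{equation}
see \cite[Problem 1094]{Bloom}. Their later computations \cite{ELS2} even support
a constant in place of $O(\log k)$. For $n>k^2$ and large $k$, all these versions
reduce to Selfridge's conjecture $p(n,k)\le n/k$. They differ only when
$n\le k^2$.

Improving on \cite{GR}, Konyagin \cite{Kon} proved that there is an absolute
constant $c>0$ such that, for large $k$,
\begin{equation}\label{Konyagin}
p(n,k)\le k\qquad\big(2k\le n\le\exp(c\log^2k)\big).
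\end{equation}
For $n\le k^2$, the version with $\sqrt k$ involves primes of a size covered by
\cite{MRSTT}, but \eqref{ELSconj} involves far smaller ones. We prove
\eqref{ELSconj} in this range, with room to spare.

\begin{thm}\label{thm2}
Fix $r\in\mathbb N$. For $2k\le n\le k^2$ put
\[
Y=\exp\Big\{\Big(\log\frac{n\log n}{k}\Big)^{15/16}\Big\}.
\]
As $k\to\infty$, uniformly in $n$, all but $o(Y/\log Y)$ of the primes
$p\in(Y/2,Y]$ satisfy $p^r\mid\binom nk$. In particular, for large $k$,
\begin{equation}\label{lpf}
p(n,k)\le\max\Big(\frac nk,\ \exp\big(2(\log\log k)^{15/16}\big)\Big)
\qquad(2k\le n\le k^2).
\end{equation}
\end{thm}

Thus, up to finitely many exceptions, \eqref{ELSconj} is equivalent to the
weakest form of the conjecture. By \eqref{Konyagin}, both hold for
$n\le\exp(c\log^2k)$. For larger $n$ Selfridge's conjecture remains open; Riasat
\cite{Ria} has recently verified it for $k\le300$, apart from the known exception
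$\binom{62}{6}$, and has bounded the number of possible counterexamples. In that
range a short elementary argument comes within a factor $k^{o(1)}$ of the
conjecture.

\begin{thm}\label{thm3}
Fix $\eps>0$. If $k$ is sufficiently large and $n>k^2$, then
$p(n,k)\le n/k^{1-\eps}$.
\end{thm}

\subsection{Heuristics}
Write $\{x\}$ for the fractional part of $x$. Legendre's formula gives
\begin{equation}\label{carry}
v_p\Big(\binom nk\Big)=\sum_{j\ge1}\Big(\Big\{\frac k{p^j}\Big\}
+\Big\{\frac{n-k}{p^j}\Big\}-\Big\{\frac n{p^j}\Big\}\Big).
\end{equation}
Each summand is $0$ or $1$; these are the carries in Kummer's theorem. In
particular, $p\nmid\bn$ if and only if $\{n/p^j\}<\frac12$ for all $j\ge1$. If
$J$ of these conditions are independent as $p$ ranges over $(P,2P]$, then only a
proportion $2^{-J}$ of the primes survives.

For fixed $j$ and small $P$, the number $n/p^j$ is too large for any known
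exponential sum estimate. We therefore let $j$ depend on the base, and count
digits from the left. For $N,m>1$ define
\begin{equation}\label{xidef}
D_N(m)=\Big\lfloor\frac{\log N}{\log m}\Big\rfloor,\qquad
\xi_i(N,m)=\frac{N}{m^{D_N(m)-i}}=m^{\,i+\{\log N/\log m\}} .
\end{equation}
However large $N$ may be, $\xi_i(N,m)$ is at most $m^{i+1}$. When $P$ exceeds
$(\log N)^2$, the function $D_N$ is constant on long intervals, and on these
$\xi_i$ is a smooth function of moderate size.

When $P$ is smaller than any power of $\log N$, the function $D_N$ jumps at every
step. We then cover $(P,2P]$ almost uniformly by short arithmetic progressions,
along each of which $\log N/\log m$ is, modulo $1$, very close to a linear
function with a prescribed small slope. On such a progression $\xi_i$ resembles
an exponential function. All of its relevant derivatives are then under control,
and Vinogradov's estimate applies.

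Passing to progressions on which a polynomial varies slowly modulo $1$ is a
familiar device; see Schmidt \cite{Sch} and Gowers \cite{Gow}. Here the slope is
prescribed as well. The detection of several conditions on the numbers
$\{n/p^j\}$ by a product of trigonometric polynomials follows Sander \cite{San}
and Ford and Konyagin \cite[\S4]{FK}.

Section \ref{sec:test} contains the derivative test that we use, and Section
\ref{sec:digits} the main exponential sum estimate. In Section \ref{sec:primes}
we pass from integer bases to prime bases. Theorems \ref{thm1}, \ref{thm2} and
\ref{thm3} are proved in Sections \ref{sec:thm1}, \ref{sec:thm2} and
\ref{sec:thm3}. Throughout, $p$ and $q$ denote primes, $e(x)=e^{2\pi ix}$, and
$\|x\|$ is the distance from $x$ to the nearest integer.

\section{A derivative test}\label{sec:test}

We quote two estimates. The first is Vinogradov's, in the form given in
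\cite[Lemma 4.1]{MRSTT}.

\begin{lem}\label{Vino}
Let $X\ge2$, $F\ge X^4$ and $\alpha\ge1$, with
$(\log\alpha)(\log F)^2<10^{-3}(\log X)^3$. Let $g$ be a smooth real function on
an interval $\cI\subset[X,2X]$, and suppose that
\[
\alpha^{-r^3}F\le\frac{x^r}{r!}|g^{(r)}(x)|\le\alpha^{r^3}F
\qquad\Big(x\in\cI,\ 1\le r\le10\Big\lceil\frac{\log F}{\log X}\Big\rceil+1\Big).
\]
Then
$\sum_{x\in\cI}e(g(x))\ll\alpha X\exp\big(-2^{-18}(\log X)^3/(\log F)^2\big)$.
\end{lem}

The second is van der Corput's \cite[Theorems 5.9 and 5.13]{Tit}.

\begin{lem}\label{vdC}
Let $j\ge2$ and $K=2^{j-1}$. If $g$ is real and
$0<\lambda\le|g^{(j)}|\le h\lambda$ on an interval $\cI$ of length $Z\ge1$, then
\[
\sum_{x\in\cI}e(g(x))\ll_j h^{2/K}Z\lambda^{1/(2K-2)}+Z^{1-2/K}\lambda^{-1/(2K-2)} .
\]
\end{lem}

Together they give a test with no restriction on the size of $F$.

\begin{lem}\label{test}
Let $X\ge2$, $F\ge1$ and $\alpha\ge2$. Let $g$ be a smooth real function on an
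interval $\cI\subset[X,2X]$, and suppose that
\begin{equation}\label{derivs}
\alpha^{-r^3}F\le\frac{X^r}{r!}|g^{(r)}(x)|\le\alpha^{r^3}F
\qquad\Big(x\in\cI,\ 1\le r\le\frac{11\log FX}{\log X}\Big).
\end{equation}
Then, for every real $\gamma$,
\[
\sum_{x\in\cI}e(\gamma x+g(x))\ll\alpha^{O(1)}X
\Big(F^{-1/2}+\exp\Big(-2^{-18}\frac{(\log X)^3}{(\log FX)^2}\Big)\Big),
\]
with absolute implied constants.
\end{lem}

\begin{proof}
The exponential on the right is at least $X^{-2^{-18}}$. We may assume that
$0\le\gamma<1$, that $\cI$ has length at least $1$, and that $\alpha\le X$.

If $F\le X^{3/2}$, Lemma \ref{vdC} with $j=2$ gives the bound
$\alpha^{O(1)}(X^{3/4}+XF^{-1/2})$. If $X^{3/2}<F<X^4$, the choice $j=5$ gives
$\alpha^{O(1)}X^{119/120}$.

If $F\ge X^4$, then $F/\alpha\ge2X$, so $\gamma x+g(x)$ satisfies the derivative
bounds of Lemma \ref{Vino} with $4\alpha$ in place of $\alpha$. Either that lemma
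applies, or $\log 4\alpha\ge10^{-3}(\log X)^3/(\log F)^2$ and the claim is
trivial.
\end{proof}

\section{Exponential sums with leading digits}\label{sec:digits}

In this section and the next, $\eps\in(0,1)$ is fixed, $P$ is sufficiently large
in terms of $\eps$, and $L=\log P$. The real numbers $N$ and $A\ge1$ and the
integer $I\ge1$ satisfy
\begin{equation}\label{H}
(2P)^{I+1}\le N\le\exp(P^A),\qquad V:=\frac{L}{A^{12}I^2}\ge L^{\eps}.
\end{equation}
In particular $A\le L^{1/12}$ and $I\le L^{1/2}$. We write $\xi_i(m)$ for
$\xi_i(N,m)$. In this section all implied constants are absolute, as are the
positive constants $c,c_0,c_1,\dots$.

\begin{prop}\label{main}
There is an absolute constant $c\in(0,1)$ with the following property. Assume
\eqref{H}, let $\gamma$ be real, and let $h_1,\dots,h_I$ be integers with
$0<\max_i|h_i|\le L$. Put $G(m)=\gamma m+\sum_{i=1}^Ih_i\xi_i(m)$. Then
\[
\Big|\sum_{P<m\le2P}e(G(m))\Big|\le Pe^{-cV}.
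\]
\end{prop}

Decreasing $I$ preserves \eqref{H} and increases $V$, so we may assume that
$h_I\ne0$. Since $V\ge L^\eps$, factors of size $L^{O(1)}$ in the bound can be
absorbed by reducing $c$. Put $t=\log N$. We treat the cases $t\le P^{1/2}$ and
$t>P^{1/2}$ separately.

\subsection{Large bases}
Suppose that $t\le P^{1/2}$, and put $X=PL/t$, so that $P^{1/2}\le X\le P/2$. For
$P<m\le2P$ the integer $D=D_N(m)$ satisfies
\[
D\ge I+1,\qquad \frac{P}{3X}\le D\le\frac PX .
\]
Hence $(P,2P]$ splits into $O(P/X)$ intervals, each of length at most $X/2$, on
which $D$ is constant.

Fix one of these intervals and a point $m_0$ in it. There
$G(y)=\gamma y+g(y)$, with $g(y)=\sum_ih_iNy^{-(D-i)}$. Put
\[
j=D-I,\qquad F=|h_I|Nm_0^{-j}=|h_I|\,\xi_I(m_0).
\]
Then $F\ge P$ and $\log F\ll IL$. Also $j\ge D/(I+1)$, so that
$1/(12I)\le jX/y\le1$, and in particular $y^{-j}\asymp m_0^{-j}$.

For $s\ge1$ we have
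\[
\frac1{r!}\frac{d^r}{dy^r}y^{-s}=(-1)^r\binom{s+r-1}{r}y^{-s-r},\qquad
\binom{s+r}{r}\le(r+1)\binom{s+r-1}{r}.
\]
Thus the $i$-th term of $g^{(r)}$ is at most $L((r+1)/P)^{I-i}$ times the $I$-th
term in absolute value. For $1\le r\le L^2$ it follows that
\[
\frac{X^r}{r!}|g^{(r)}(y)|\asymp F\binom{j+r-1}{r}\Big(\frac Xy\Big)^r,
\qquad
\frac{(12I)^{-r}}{r!}\le\binom{j+r-1}{r}\Big(\frac Xy\Big)^r\le1 .
\]
After translating the interval by an integer into $[X,2X]$, we may apply Lemma
\ref{test} with $\alpha\ll I$; only $O(I)$ derivatives are required. The sum over
the interval is therefore $\ll I^{O(1)}X\exp(-c_1L/I^2)$. Since $L/I^2\ge V$,
summing over the intervals proves Proposition \ref{main} in this case.

\subsection{Small bases: the choice of progressions}
Now suppose that $P^{1/2}<t\le P^A$. Define
\[
\phi(y)=\frac t{\log y},\qquad a_r(y)=\frac{\phi^{(r)}(y)}{r!},
\]
so that $\xi_i(m)=m^{i+\{\phi(m)\}}$. Differentiating
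$\phi(y)=t\int_0^\infty y^{-\sigma}d\sigma$ gives, for $r\ge1$,
\[
(-1)^ra_r(y)=\frac{t}{ry^r}\int_0^\infty\sigma\prod_{i=1}^{r-1}
\Big(1+\frac\sigma i\Big)y^{-\sigma}\,d\sigma .
\]
The product lies between $1$ and $(er)^\sigma$. Therefore
\begin{equation}\label{ar}
|a_r(y)|\asymp\frac{t}{ry^rL^2}\qquad(P/2\le y\le2P,\ 1\le r\le L^2).
\end{equation}

Put
\[
R=\Big\lceil\frac{2\log t}{L}\Big\rceil,\qquad M=t^{1/(R+1/2)},\qquad
q_0=\lfloor P/M\rfloor .
\]
Then
\begin{equation}\label{RM}
2\le R\le3A,\qquad P^{1/5}\le M\le P^{1/2},\qquad t=M^{R+1/2}.
\end{equation}
The common differences of our progressions will be multiples of $q_0$. The reason
is that $t(q_0/P)^r$ is then large for $r\le R$ and small for $r>R$, with no
borderline index.

Let $c_0\le1/260$ be a small absolute constant, to be fixed in Lemma
\ref{cover}, and set
\begin{gather*}
X=\big\lfloor\exp(c_0L/R^4)\big\rfloor,\qquad \beta=\frac1{XL},\qquad
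\Delta=X^{-3R},\\
B=\Delta^{-R}=X^{3R^2},\qquad H=B^4,\qquad Q=2H .
\end{gather*}
We have $\log X\gg L^{2/3}$, so $X$ exceeds any fixed power of $L$. Also
$\log(4QX^2)\le13R^2\log X$, whence
\begin{equation}\label{small}
(4QX^2)^{R+2}\le P^{1/20}.
\end{equation}
The set of common differences is
\[
\cD=\{q_0q:\ q\text{ prime},\ H<q\le2H\}.
\]
Chebyshev's estimates give $|\cD|\ge B^3$. By \eqref{RM} and \eqref{small},
\begin{equation}\label{short}
4dX^2\le 4QX^2P/M\le P^{17/20}\qquad(d\in\cD).
\end{equation}

Let $\tau(u)=\Delta^{-1}\max(0,1-\|u\|/\Delta)$. Its Fourier coefficients are
$\widehat\tau(0)=1$ and
$\widehat\tau(\nu)=(\sin\pi\nu\Delta)^2/(\pi\nu\Delta)^2$ for $\nu\ne0$. They sum
to $\tau(0)=1/\Delta$, and those with $|\nu|>H$ sum to at most $1/(\Delta^2H)$.
Hence the function
\[
W(u_1,\dots,u_R)=\tau(u_1-\beta)\,\tau(u_2)\cdots\tau(u_R)
\]
satisfies $0\le W\le B$ and
\begin{equation}\label{What}
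\widehat W(\mathbf 0)=1,\qquad\sum_{\nu\in\mathbb Z^R}|\widehat W(\nu)|=B,\qquad
\sum_{\max_r|\nu_r|>H}|\widehat W(\nu)|\le\frac{RB}{\Delta H}\le B^{-2}.
\end{equation}
For $d\in\cD$ define
\[
W_d(y)=W\big(d\,a_1(y),\,d^2a_2(y),\dots,d^Ra_R(y)\big),
\]
and put
\[
\Omega(m)=\frac1{|\cD|X}\sum_{d\in\cD}\ \sum_{X<x\le2X}W_d(m-dx).
\]
Thus $\Omega(m)$ is a weighted count of the progressions
$\{m_0+dx:X<x\le2X\}$ that contain $m$ and have $W_d(m_0)\ne0$. The next lemma
shows that these progressions cover $(P,2P]$ almost uniformly.

\begin{lem}\label{cover}
If $c_0$ is small enough, then $\sum_{P<m\le2P}(\Omega(m)-1)^2\ll P/B$.
\end{lem}

\begin{proof}
The sum is the average, over $d,d'\in\cD$ and integers $x,x'\in(X,2X]$, of
\begin{equation}\label{corr}
\sum_{P<m\le2P}\big(W_d(m-dx)-1\big)\big(W_{d'}(m-d'x')-1\big).
\end{equation}
The terms with $d=d'$ contribute $\ll PB^2/|\cD|\le P/B$ to this average.

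Suppose that $d=q_0q$ and $d'=q_0q'$ with $q\ne q'$. Expand both factors in
\eqref{corr} into Fourier series. By \eqref{What}, frequencies with a coordinate
larger than $H$ in absolute value contribute $O(P/B)$. It remains to prove that
\begin{equation}\label{goal}
\sum_{P<m\le2P}e(g(m))\ll PB^{-3},
\end{equation}
where
\[
g(y)=\sum_{r=1}^R\big(\nu_rd^ra_r(y-dx)+\nu_r'd'^{\,r}a_r(y-d'x')\big),
\]
and $\nu,\nu'$ are nonzero integer vectors with coordinates in $[-H,H]$.

Let $s$ be the least index with $(\nu_s,\nu_s')\ne(0,0)$, and put
\[
b=\nu_sq^s+\nu_s'q'^{\,s},\qquad F=|b|\,t\,(q_0/P)^s .
\]
Since $q$ and $q'$ are distinct primes larger than $H$, we have $b\ne0$. Thus
$1\le|b|\le Q^{R+1}$. By \eqref{RM} and \eqref{small},
\[
P^{1/11}\le2^{-R}M^{1/2}\le F\le P^R .
\]

Let $1\le l\le11(R+1)$ and $P\le y\le2P$. We use the identity
$a_r^{(l)}/l!=\binom{r+l}{l}a_{r+l}$, and write $2^{O(R)}$ for a quantity whose
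logarithm is $O(R)$. By \eqref{ar}, the expression
\begin{equation}\label{mainterm}
b\,q_0^s\binom{s+l}{l}a_{s+l}(y)
\end{equation}
has absolute value $2^{O(R)}FP^{-l}L^{-2}$. It differs from $g^{(l)}(y)/l!$ in two
ways.

First, the shifts $dx$ and $d'x'$ in the term $r=s$ have been dropped. They are at
most $2XQq_0$, so by the mean value theorem and \eqref{ar} the resulting error is
at most
\[
2^{O(R)}H(Qq_0)^s\cdot XQq_0\cdot tP^{-s-l-1}L^{-2}.
\]
Second, the terms with $s<r\le R$ have been omitted. Each of them is at most
\[
2^{O(R)}H(Qq_0)^r\,tP^{-r-l}L^{-2}.
\]
As $q_0/P\le1/M$, the ratio of the total error to \eqref{mainterm} is at most
\[
2^{O(R)}Q^{R+2}X/M\le2^{O(R)}P^{-3/20}=o(1).
\]

Hence $g$ satisfies \eqref{derivs} on $(P,2P]$, with $P$ in place of $X$ and
$\alpha=2^{O(R)}L^2$. Since $R\ll L^{1/12}$ and $L/R^2\gg L^{5/6}$, Lemma
\ref{test} gives
\[
\sum_{P<m\le2P}e(g(m))\ll P\exp(-c_2L/R^2),
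\]
where $c_2$ does not depend on $c_0$. Finally $B^3\le\exp(9c_0L/R^2)$, so
\eqref{goal} holds on taking $c_0=\min(1/260,c_2/9)$.
\end{proof}

\subsection{Small bases: the sum over a progression}

\begin{lem}\label{prog}
Let $d\in\cD$, and let $m_0\in[P/2,2P]$ be an integer with $W_d(m_0)\ne0$. Then
\[
\sum_{X<x\le2X}e\big(G(m_0+dx)\big)\ll Xe^{-c_3V}.
\]
\end{lem}

\begin{proof}
By the definition of $W_d$, there are integers $\kappa_1,\dots,\kappa_R$ with
\[
|d\,a_1(m_0)-\kappa_1-\beta|\le\Delta,\qquad
|d^ra_r(m_0)-\kappa_r|\le\Delta\quad(2\le r\le R).
\]
On the complex disc $|y-m_0|\le P/4$, the function $\phi$ is holomorphic and
bounded by $t$. Thus $|a_r(m_0)|\le t(4/P)^r$ for every $r$. For complex $z$ with
$|z|\le X^2$ put
\[
\Theta(z)=\phi(m_0+dz)-\sum_{r=1}^R\kappa_rz^r .
\]
By \eqref{RM}, \eqref{small} and \eqref{short}, the terms of degree greater than
$R$ in the Taylor series of $\Theta$ contribute at most
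\[
2t\,(4QX^2/M)^{R+1}\le2P^{1/20}M^{-1/2}\le2P^{-1/20}.
\]
Moreover $\sum_{r\le R}\Delta X^{2r}\le RX^{-R}\le1/X$. Therefore
\begin{equation}\label{linear}
\Theta(z)=\phi(m_0)+\beta z+O(1/X)\qquad(|z|\le X^2).
\end{equation}

Cauchy's estimate now gives $\Theta'(x)=\beta+O(X^{-3})$ for $X\le x\le2X$. So
$\Theta$ is increasing on this interval, and its total increase is $O(1/L)$. It
follows that $(X,2X]$ is a union of at most two intervals on which
$\kappa_0=\lfloor\Theta(x)\rfloor$ is constant. Let $\cI$ be one of them.

For integers $x\in\cI$ we have $\{\phi(m_0+dx)\}=\Theta(x)-\kappa_0$. Hence
\[
G(m_0+dx)=\gamma m_0+\gamma dx+g(x),
\]
where
\[
g(z)=\sum_{i=1}^Ih_i\exp\big((i+\Theta(z)-\kappa_0)\log(m_0+dz)\big).
\]
The function $g$ is holomorphic for $|z|\le X^2$ and real on the real axis. Put
$\theta_0=\phi(m_0)-\kappa_0$, so that $-O(1/L)\le\theta_0\le1+O(1/L)$.

For $|z|\le X^2$, \eqref{short} gives
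$\log(m_0+dz)=\log m_0+O(P^{-3/20})$. Also $|i+\theta_0+\beta z|\ll X$, and
$X^2\le P^{1/20}$. By \eqref{linear}, the $i$-th exponent in $g(z)$ is therefore
\[
(i+\theta_0+\beta z)\log m_0+O(L/X).
\]
The terms with $i<I$ have total size $O(L/P)$ relative to the term $i=I$.
Consequently
\begin{equation}\label{expo}
g(z)=F_0\,e^{\lambda z}\big(1+O(L/X)\big)\qquad(|z|\le X^2),
\end{equation}
where $F_0=h_Im_0^{I+\theta_0}$ and $\lambda=\beta\log m_0$. Note that
$\frac12\le\lambda X\le2$.

Let $x\in\cI$ and $1\le r\le L^2$. The circle $|z-x|=r/\lambda$ lies in the disc
$|z|\le X^2$. Applying Cauchy's estimate on it to $g(z)-F_0e^{\lambda z}$, we get
\[
\frac{g^{(r)}(x)}{r!}
=F_0e^{\lambda x}\lambda^r\Big(\frac1{r!}+O\Big(\frac LX\Big(\frac er\Big)^r\Big)\Big)
=\frac{F_0e^{\lambda x}\lambda^r}{r!}\big(1+O(L^2/X)\big),
\]
because $r!(e/r)^r\ll\sqrt r$.

Put $F=|F_0|$. Then $F\ge P^{1/2}$ and $\log FX\ll IL$, so that
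$11\log(FX)/\log X\le L^2$. Thus \eqref{derivs} holds with an absolute constant
$\alpha$. Since
\[
\frac{(\log X)^3}{(\log FX)^2}\gg\frac{L}{R^{12}I^2}\gg V,
\]
the claim follows from Lemma \ref{test}.
\end{proof}

\subsection{Completing the proof}
By Lemma \ref{cover} and the Cauchy--Schwarz inequality,
\[
\sum_{P<m\le2P}e(G(m))=\sum_{P<m\le2P}\Omega(m)e(G(m))+O(PB^{-1/2}),
\]
and $\sum_{P<m\le2P}\Omega(m)\ll P$. Writing $m=m_0+dx$, the sum on the right
becomes
\[
\frac1{|\cD|}\sum_{d\in\cD}\sum_{m_0}W_d(m_0)\,\frac1X
\sum_{\substack{X<x\le2X\\ P<m_0+dx\le2P}}e\big(G(m_0+dx)\big).
\]
For each $d$, \eqref{short} shows that only $O(P^{17/20})$ values of $m_0$ give a
progression which meets $(P,2P]$ without being contained in it. Since
$W_d\le B\le P^{1/20}$, these contribute $O(P^{9/10})$.

To the progressions contained in $(P,2P]$ we apply Lemma \ref{prog}. Their total
weight is at most $\sum_{P<m\le 2P}\Omega(m)\ll P$. Altogether,
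\[
\sum_{P<m\le2P}e(G(m))\ll Pe^{-c_3V}+PB^{-1/2}+P^{9/10}.
\]
As $\log B\gg L/R^2\gg V$ and $V\le L$, this proves Proposition \ref{main}.

\section{Detecting digits in prime bases}\label{sec:primes}

We need only upper bounds for primes, so a sieve is enough.

\begin{prop}\label{primes}
Fix a Riemann integrable function $w:[0,1)\to[0,\infty)$ and a number
$\mu>\int_0^1w$. Assume \eqref{H}, with $P$ large in terms of $\eps$, $w$ and
$\mu$. If $\cJ\subset\{1,\dots,I\}$ has $J\le L^{\eps/2}$ elements, then
\[
\sum_{P<p\le2P}\ \prod_{i\in\cJ}w\big(\{\xi_i(N,p)\}\big)
\ll_{\eps,w,\mu}\mu^JA^{12}I^2\,\frac{P}{\log P}.
\]
\end{prop}

\begin{proof}
Choose a real trigonometric polynomial $T$ of period $1$ and mean $\mu$, with
$T\ge w$ on $[0,1)$. Let $K\ge\mu$ be the sum of the absolute values of its
coefficients. We may assume that its degree is at most $L$. Put
\[
\rho(m)=\prod_{i\in\cJ}T(\xi_i(m))\ge0 .
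\]
Expand this product, and detect the condition $\ell\mid m$ by
$\ell^{-1}\sum_{a=1}^\ell e(am/\ell)$. Proposition \ref{main} then gives,
uniformly in $\ell\ge1$,
\[
\sum_{\substack{P<m\le2P\\ \ell\mid m}}\rho(m)=\frac{\mu^JP}{\ell}+O\big(K^JPe^{-cV}\big).
\]

Let $z=e^{cV/4}$, so that $2\le z<P$. Selberg's sieve \cite[Chapter 3]{HR}
supplies real numbers $\lambda_\ell$, for $\ell\le z$, with
\[
\lambda_1=1,\qquad|\lambda_\ell|\le1,\qquad
\sum_{\ell,\ell'\le z}\frac{\lambda_\ell\lambda_{\ell'}}{[\ell,\ell']}\le\frac1{\log z}.
\]
Hence
\[
\sum_{P<p\le2P}\rho(p)\le\sum_{P<m\le2P}\rho(m)
\Big(\sum_{\ell\mid m,\ \ell\le z}\lambda_\ell\Big)^2
\ll\frac{\mu^JP}{V}+K^JPe^{-cV/2}.
\]
Since $J\le V^{1/2}$, the second term is bounded by a constant multiple of the
first. The result follows from the definition of $V$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

We may assume that $\eps<1/20$ and that $n$ is large. The primes in
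$(\sqrt n/2,n]$ contribute $O(1)$, by Mertens' theorem. It therefore suffices to
bound the sum of
\[
S(P)=\sum_{P<p\le2P,\ p\,\nmid\,\bn}\frac1p
\]
over the powers of two $P$ with $y/2\le P\le\sqrt n/2$. For such $P$ put
$L=\log P$ and
\[
A=1+\frac{\log\log n}{L},\qquad
I=\min\Big(\lceil5\log L\rceil,\ \Big\lfloor\frac{\log n}{\log2P}\Big\rfloor-1\Big).
\]
Then $I\ge1$ and $(2P)^{I+1}\le n\le\exp(P^A)$. Since
$\log\log n\ll L^{13/(12+13\eps)}$, we also have $A^{12}\ll L^{1-13\eps}$. Thus
\eqref{H} holds with $N=n$.

If $P<p\le2P$ and $1\le i\le I$, then $\xi_i(n,p)=n/p^j$ for some integer
$j\ge1$. So $p\nmid\bn$ implies that $\{\xi_i(n,p)\}<\frac12$ for all these $i$.
Apply Proposition \ref{primes} with $w$ the indicator function of $[0,\frac12)$,
with $\mu=\frac23$ and with $\cJ=\{1,\dots,I\}$. This gives
\begin{equation}\label{SP}
S(P)\ll_\eps\Big(\frac23\Big)^{I}\frac{A^{12}I^2}{L}.
\end{equation}

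If $I=\lceil5\log L\rceil$, then $(2/3)^I\le L^{-2}$ and $A^{12}I^2\le L$. Hence
$S(P)\ll_\eps L^{-2}$, and the sum over these $P$ is $O_\eps(1)$.

Otherwise $I<5\log L$ and
\[
\frac{\log n}{I+2}<\log2P\le\frac{\log n}{I+1}.
\]
In this case $\log n\ll L\log L$, so $A\ll1$. For each value of $I$, the sum of
$1/L$ over the corresponding powers of two is $O(1)$. By \eqref{SP}, these $P$
contribute
\[
\ll_\eps\sum_{I\ge1}I^2(2/3)^I\ll1 .
\]

This proves the first assertion. Mertens' theorem now gives
\[
f(n)\le\log\log y+O_\eps(1)=\Big(\frac{12}{13}+\eps\Big)\log\log\log n+O_\eps(1).
\]
The left side of \eqref{EGRSconj} equals $\log\log n-f(n)+O(1)$, so the remaining
assertions follow. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

Formula \eqref{carry} is linear in its three fractional parts. We can therefore
treat $k$, $n-k$ and $n$ one at a time, and need no information about their joint
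distribution. Put
\[
\Lambda=\log\frac{n\log n}{k},\qquad P=\frac Y2,\qquad L=\log P,\qquad
J=\lfloor(\log L)^2\rfloor .
\]
For large $k$ we have $\log\log k\le\Lambda\le2\log k$ and
$L\sim\Lambda^{15/16}$.

Let $N\in\{k,n-k,n\}$, so that $k\le N\le n$, and set
\[
U=\Big\lceil\frac{\log(N/k)}{L}\Big\rceil,\qquad I=U+J,\qquad
A=1+\frac{\log\log n}{L}.
\]
Both $A$ and $I$ are $O(\Lambda/L)=O(L^{1/15})$. Hence $A^{12}I^2\ll L^{14/15}$.
Next,
\[
(I+1)\log2P\le\log(N/k)+O(\Lambda/L+JL)\le\log N,
\]
because $\Lambda/L+JL\ll\Lambda^{15/16}(\log\Lambda)^2=o(\log k)$. Also
$N\le\exp(P^A)$. Thus \eqref{H} holds with $\eps=1/20$, and $J\le L^{1/40}$.

Write $\psi(x)=\{x\}-\frac12$. The two functions
$w_\pm(x)=\exp(\pm\psi(x)-\frac1{12})$ satisfy
\[
\int_0^1w_\pm=2e^{-1/12}\sinh\tfrac12<0.96 .
\]
Let $0\le u\le U$ be an integer, and suppose that
\begin{equation}\label{bad}
\Big|\sum_{i=u+1}^{u+J}\psi\big(\xi_i(N,p)\big)\Big|>\frac J{12}.
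\end{equation}
Then $\prod_{i=u+1}^{u+J}w_\pm(\{\xi_i(N,p)\})>1$ for one choice of sign. By
Proposition \ref{primes}, this happens for $O(0.96^JP)$ primes $p\in(P,2P]$.
Summing over $u$ and over the three values of $N$, we see that all but
\[
O(0.96^JLP)=o(P/L)
\]
of these primes fail \eqref{bad} for every $N$ and $u$.

Let $p$ be such a prime, and consider the $J$ exponents $j=D_k(p)-i$ with
$1\le i\le J$. They are positive, since $k\ge(2P)^{J+1}$. For each $N$, the
integer $u=D_N(p)-D_k(p)$ lies in $[0,U]$, and by \eqref{xidef},
\[
N/p^{\,j}=\xi_{u+i}(N,p).
\]
All the summands in \eqref{carry} are nonnegative. Keeping only these $J$ values
of $j$, we obtain
\[
v_p\Big(\binom nk\Big)\ge\frac J2+\sum_j\Big(\psi\Big(\frac k{p^j}\Big)
+\psi\Big(\frac{n-k}{p^j}\Big)-\psi\Big(\frac n{p^j}\Big)\Big)
\ge\frac J2-\frac{3J}{12}=\frac J4 .
\]
As $J\to\infty$ with $k$, this proves the first assertion. In particular,
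$p(n,k)\le Y$ for large $k$.

It remains to deduce \eqref{lpf}. If $n/k\ge\log n$, then
\[
\log Y=\Lambda^{15/16}\le\Lambda/2\le\log(n/k).
\]
If $n/k<\log n$, then $\Lambda\le2\log\log n\le2\log(2\log k)$, and so
$\log Y\le2(\log\log k)^{15/16}$ for large $k$. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec:thm3}

Since $n/k>k$, we may assume that $p(n,k)>k$. Then $\log n\gg\log^2k$, by
\eqref{Konyagin}. As in \cite{ELS2}, write $n-i=a_ib_i$ for $0\le i<k$, where the
prime factors of $a_i$ are at most $k$ and those of $b_i$ exceed $k$. Our
assumption gives
\[
\prod_ia_i=k!,\qquad\prod_ib_i=\binom nk .
\]
Hence
\begin{equation}\label{def}
\#\{i:b_i=1\}\le\frac{\log k!}{\log(n-k)}\ll\frac k{\log k}.
\end{equation}

Fix an integer $s\ge2$ with $2/(s+1)<\eps$. Let $\omega_i$ be the number of primes
in $(k^{1/(s+1)},k^{1/s}]$ that divide $n-i$. A product $m$ of at most $s$ such
primes satisfies $m\le k$, so it divides between $k/(2m)$ and $2k/m$ of the
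numbers $n-i$. By Mertens' theorem, for large $k$,
\[
\sum_i\binom{\omega_i}{s-1}\gg_sk,\qquad\sum_i\binom{\omega_i}{s}\ll_sk .
\]
Let $E=\{i:\omega_i\ge s-1\}$. For every integer $\omega\ge0$ we have
$\binom\omega{s-1}^{s/(s-1)}\ll_s1+\binom\omega s$. H\"older's inequality
therefore gives
\[
k\ll_s\sum_{i\in E}\binom{\omega_i}{s-1}\ll_s|E|^{1/s}k^{1-1/s},
\]
that is, $|E|\gg_sk$.

By \eqref{def}, if $k$ is large then some $i\in E$ has $b_i>1$. For this $i$,
\[
p(n,k)\le b_i\le\frac n{a_i}\le\frac{n}{k^{(s-1)/(s+1)}}\le\frac n{k^{1-\eps}},
\]
as required. \qed

\end{document}
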